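# Invariant metrics of negative type on abelian groups need not embed into $L_1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the conjecture of Austin, Naor and Valette that every translation-invariant metric of negative type on an abelian group has a bi-Lipschitz embedding into $L_1$. More strongly, we show that the Goemans–Linial relaxation of uniform Sparsest Cut has unbounded integrality gap on abelian Cayley graphs. The worst gap on at most $n$ vertices lies between $(\log\log n)^{1/2-o(1)}$ and $O(\log\log n)$. The previous bounds were $16/15$ and $O(\sqrt{\log n})$. For Sparsest Cut on these graphs we also give an $O(\log\log n)$-approximation in polynomial time and a constant-factor approximation in subexponential time.

## 1. Introduction

A semimetric has *negative type* if its square root embeds isometrically into Hilbert space. We write an invariant semimetric on an abelian group as $\rho(x-y)$.

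Let $G$ be the Cayley graph of an abelian group $\Gamma$ of order $n\ge2$, with a symmetric generating multiset $S$ of size $d$. Norms, variances and Fourier coefficients of functions refer to Haar probability measure. For $f:\Gamma\to\mathbb R$, and for $V\subset\Gamma$ of density $v\in(0,1)$, put
$$b(f)=\mathbb E_{s\in S}\|f(\cdot+s)-f\|_1,\qquad \psi(V)=\frac{b(1_V)}{2v(1-v)},\qquad \psi(G)=\min_V\psi(V).$$
Computing $\psi(G)$ is the uniform Sparsest Cut problem. The Goemans–Linial semidefinite program replaces cuts by semimetrics of negative type. Averaging over translations shows that its value is
$$\mathrm{SDP}(G)=\min_\rho\frac{\mathbb E_{s\in S}\,\rho(s)}{\mathbb E_{x\in\Gamma}\,\rho(x)}\le\psi(G),$$
where $\rho\neq0$ is invariant and of negative type. The *integrality gap* is $\psi(G)/\mathrm{SDP}(G)$.

### Previous results

Khot and Vishnoi [KV] showed that metrics of negative type need not embed into $L_1$. Devanur, Khot, Saket and Vishnoi [DKSV] showed that the uniform gap is unbounded on general graphs. There is an invariant counterexample to embeddability on the Heisenberg group [LN, CK]. For abelian groups the best results we know of are the following.

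* Austin, Naor and Valette [ANV] proved that invariant metrics of negative type on finite abelian groups of exponent $m$ embed into $L_1$ with distortion $O(\log m)$. They conjectured that such metrics embed with bounded distortion on every abelian group. Chang, Naor and Ren [CNR, Remark 23] record the conjecture as open.
* The gap is $O(\sqrt{\log n})$ by Arora, Rao and Vazirani [ARV], and $O(\sqrt d)$ by Oveis Gharan and Trevisan [T]. Stamoulis [S] gave examples with gap $16/15$.
* Trevisan [T] asked for a polynomial-time constant-factor approximation. D'Orsi, Jones, Ruotolo, Vadhan and Zhang [DJRVZ] obtained a $(1+\varepsilon)$-approximation in time $n^{O(1)}\exp((d/\varepsilon)^{O(d)})$. For unrestricted degree, they left open even a subexponential-time constant-factor approximation.

### New results

Throughout, $c$ and $C$ are positive absolute constants that may change from line to line.

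**Theorem 1.** For every sufficiently large prime $p$ there are a Cayley graph $G$ of a finite $\mathbb F_p$-vector space $\Gamma$, with $\log d\asymp\log\log n\asymp\log p$, and an invariant metric $\rho$ of negative type on $\Gamma$, such that
$$\psi(G)\ \ge\ c\,\frac{\sqrt{\log p}}{\log\log p}\cdot\frac{\mathbb E_s\,\rho(s)}{\mathbb E_x\,\rho(x)}.$$
Hence both the integrality gap of $G$ and the $L_1$-distortion of $(\Gamma,\rho)$ are at least $c\sqrt{\log p}/\log\log p$.

**Corollary 2.** There is a translation-invariant metric of negative type on $\mathbb Z$ with no bi-Lipschitz embedding into $L_1$.

A *character* is a homomorphism $\theta:\Gamma\to\mathbb T=\mathbb R/\mathbb Z$. Let $\|t\|$ be the distance from $t$ to $\mathbb Z$, and put
$$w(G)=\min_{\theta\ne0}\mathbb E_{s\in S}\|\theta(s)\|.$$

**Theorem 3.** If $\theta$ attains $w(G)$, then $V=\theta^{-1}[0,\frac12)$ has $\psi(V)\le\frac92w(G)$. Moreover
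$$w(G)\le\min\{4\log(1+4d),\ 5\log(1+2\log n)\}\cdot\mathrm{SDP}(G).$$
Thus the gap is $O(\min\{\log(2d),\log\log n\})$, and trying all characters achieves this approximation ratio in polynomial time.

**Theorem 4.** For $0<\varepsilon\le\frac12$ there is a randomized $O(\log(1/\varepsilon))$-approximation to Sparsest Cut on abelian Cayley graphs that runs in time $n^{O(1)}\exp(O(n^\varepsilon))$.

In both algorithms the group and its generators are part of the input. We do not settle Trevisan's polynomial-time question, although Theorem 1 shows that the Goemans–Linial relaxation cannot answer it. We also leave the exponent of $\log\log n$ in the gap undetermined between $1/2$ and $1$.

### Method

We start from the idea of Barber and Erde [BE]. They study edge boundary in Cayley graphs of $\mathbb Z^d$ by pushing a set along a random word in the generators and telescoping the cost. Edge boundary then behaves like the perimeter defined by the zonotope of the generators.

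Here, pushing repeatedly along one generator gives a tail bound for the Fourier spectrum, which proves Theorems 3 and 4. If $\Gamma=\mathbb Z^d/\Lambda$ is presented by $S$, then $d\,w(G)$ is the least width of the zonotope $[0,1]^d$ over directions in $\Lambda^*\setminus\mathbb Z^d$.

For Theorem 1, pushing along a random word shows that cuts must pay a zonotope perimeter $\int\mathbb E|u\cdot\nabla F|$. A metric of negative type turns out to need little more than a Lipschitz bound along each generator $u$. We arrange $J$ nested scales whose costs combine in $\ell_2$ for the perimeter and in $\ell_\infty$ for the Lipschitz bound. A quotient by a random code, in the spirit of Khot and Naor [KN], forces every cut to pay a total of order $J$ over the scales.

## 2. Two pushing lemmas

By Parseval's identity, an invariant semimetric has negative type exactly when
$$\rho(x)=\sum_{\theta\ne0}\mu(\theta)\,(1-\cos2\pi\theta(x)),\qquad\mu\ge0.\tag{1}$$
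The total mass of $\mu$ is then $\mathbb E_x\rho(x)$. For a $\{0,1\}$-valued $f$, the semimetric $\frac12\|f(\cdot+x)-f\|_1$ has this form with $\mu=|\hat f|^2$.

**Lemma 5.** If $\rho$ in (1) is a semimetric, then $\mu\{\theta:\|\theta(s)\|\ge t\}\le\rho(s)/t$ for all $s\in\Gamma$ and $t>0$.

*Proof.* Let $m=\lceil1/t\rceil$. If $\|\theta(s)\|\ge t$, then $\big|\frac1m\sum_{r=0}^{m-1}e^{2\pi ir\theta(s)}\big|\le\frac1{2mt}\le\frac12$. Telescoping gives $\rho(rs)\le r\rho(s)$, so
$$\tfrac12\,\mu\{\|\theta(s)\|\ge t\}\le\frac1m\sum_{r=0}^{m-1}\rho(rs)\le\frac{m-1}2\rho(s)\le\frac{\rho(s)}{2t}.\qquad\square$$

**Lemma 6.** Some $V\subset\Gamma$ of density in $[\frac14,\frac12]$ has $b(1_V)\le2\psi(G)$.

*Proof.* Start with an optimal set $V$ of density $v\le\frac12$. While $v<\frac14$, choose $x$ such that $V\cap(V+x)$ has density at most $v^2$, and replace $V$ by $V\cup(V+x)$. The density and the boundary at most double, while $\log\frac1{1-v}$ at least doubles. Hence $b(1_V)/\log\frac1{1-v}$ never increases. It starts at most $2\psi(G)$, and at the end $\log\frac1{1-v}\le\log2$. $\square$

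Lemma 6 also holds for weighted generators, and it does not require $G$ to be connected.

## 3. Upper bounds

Suppose $\mu$ in Lemma 5 is a probability measure. Take elements $s_1,\dots,s_k$ and weights $c_i>0$. Put $X_i(\theta)=c_i\|\theta(s_i)\|$ and $a_i=c_i\rho(s_i)$, and suppose $\sum a_i\le\sigma$. Then
$$\mu\{X_i\ge t\}\le\min(1,a_i/t)\le\frac{2a_i}{a_i+t}.$$
Integrate over $t\in[0,L]$. Since $a\log(1+L/a)$ is concave and increasing in $a$,
$$\mathbb E_\mu\sum_{i=1}^k\min(X_i,L)\le2\sigma\log(1+kL/\sigma).\tag{2}$$
This way of summing weak-type bounds goes back to Stein and Weiss [SW].

**Proof of Theorem 3.** The set $V$ is the preimage of an arc in the cyclic group $\theta(\Gamma)$. Its density lies in $[\frac12,\frac23]$, and $\|1_V(\cdot+s)-1_V\|_1\le2\|\theta(s)\|$. Hence $\psi(V)\le\frac92w(G)$.

Now let $\rho$ be optimal, with mean $1$, and put $\sigma=\mathrm{SDP}(G)>0$. Apply (2) to $S$ with $c_i=1/d$ and $L=4\sigma$. With probability at least $\frac34$, every $X_i$ is at most $L$. With probability at least $\frac12$, the sum in (2) is at most $4\sigma\log(1+4d)$. A character with both properties gives the first bound.

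For the second bound, let $t=2\log n$ and let $q(x)=e^{-t\rho(x)}/Z$, normalized so that $\sum_xq(x)=1$. The entropy of $q$ is $t\sum_x q(x)\rho(x)+\log Z\le\log n$, and $Z\ge1$. Hence $\sum_x q(x)\rho(x)\le\frac12$.

The function $q$ is positive definite by Schoenberg's theorem. Therefore
$$\nu(\theta)=\mu(\theta)\sum_xq(x)\cos2\pi\theta(x)$$
satisfies $0\le\nu\le\mu$ and has mass $1-\sum_x q(x)\rho(x)\ge\frac12$. For each $s$,
$$
\begin{aligned}
16\sum_\theta\nu(\theta)\|\theta(s)\|^2
&\le\sum_xq(x)\big(\rho(x+s)+\rho(x-s)-2\rho(x)\big)\\
&=\sum_x\big(q(x)-q(x+s)\big)\big(\rho(x+s)-\rho(x)\big)\le t\rho(s)^2.
\end{aligned}
$$
The last step uses the triangle inequality and $|e^a-e^{a'}|\le|a-a'|(e^a+e^{a'})/2$.

If $\rho(s)>0$, use $y\le\min(y,L)+y^2/L$ with $L=t\rho(s)$, together with (2) for $k=1$. This gives
$$\sum_\theta\nu(\theta)\|\theta(s)\|\le\big(2\log(1+t)+\tfrac1{16}\big)\rho(s).$$
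If $\rho(s)=0$, both sides vanish. Averaging over $s$ yields $w(G)\le(4\log(1+t)+\frac18)\sigma\le5\sigma\log(1+t)$. $\square$

**Proof of Theorem 4.** Basu, Kothari, Meka and Tudose [BKMT, Theorem 1.5] show how to find, in randomized polynomial time, a weighted Cayley graph on $\Gamma$ with $k\le C\log n$ generators whose Laplacian quadratic form is within a factor $2$ of that of $G$. We may therefore assume that $G$ has generators $s_1,\dots,s_k$ with weights $c_i$, and define $b,\psi,w$ using these weights.

Let $Q=C\varepsilon^{-3}$ and $K=C\log Q$, with both constants large. If $w\le K\psi(G)$, the best character cut suffices. Suppose otherwise.

Take $f=1_V$ from Lemma 6, and let $\mu=|\hat f|^2/\operatorname{Var}f$ on nonzero characters. Then $\sum a_i\le6\psi(G)\le\sigma:=6w/K$. Put $L=Q\sigma/k$, and let $\Sigma$ be the set of nonzero characters with
$$\sum_i\min(X_i,L)<\frac w2\qquad\text{and}\qquad\sum_i\sqrt{\lfloor X_i/L\rfloor}\le\frac k{\sqrt Q}.$$
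The algorithm can compute $\Sigma$. By (2), the first sum has mean at most $2\sigma\log(1+Q)$. By Lemma 5, the second has mean at most $(\sigma/L)\sum_{r\ge1}r^{-3/2}\le3k/Q$. Markov's inequality gives $\mu(\Sigma)\ge1-10^{-4}$.

Represent $\theta(s_i)$ in $(-\frac12,\frac12]$ and set $z_i(\theta)=\operatorname{sgn}(\theta(s_i))\lfloor X_i/L\rfloor$. If $\theta,\theta'\in\Sigma$ have the same vector $z$, then
$$X_i(\theta-\theta')\le\min(X_i(\theta),L)+\min(X_i(\theta'),L).$$
The sum over $i$ is less than $w$, so $\theta=\theta'$. Counting the possible vectors $z$ gives
$$|\Sigma|\le Q^{k/\sqrt Q}\Big(\sum_{z\in\mathbb Z}Q^{-\sqrt{|z|}}\Big)^k\le\exp\big(Ck\log Q/\sqrt Q\big)\le n^\varepsilon.$$

We finish by subspace enumeration and cut improvement, following the scheme used in [DJRVZ]. Enumerate a $\frac1{100}$-net of the $L_2$ unit ball of real functions with spectrum in $\Sigma$. For each net point $g$, solve the linear program that minimizes $b(F)$ subject to $\|F-g\|_1\le\frac1{50}$. Then test all level sets of $F$.

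For some $g$, the function $f-\mathbb Ef$ is feasible. For that $g$ we have $b(F)\le2\psi(G)$ and $\mathbb E_{x,y}|F(x)-F(y)|\ge\frac38-\frac4{50}>\frac14$. So some level set has sparsity at most $8\psi(G)$. The algorithm returns the best of these level sets and the character cut. $\square$

## 4. A gap on a torus

Fix a large prime $p$, and identify $\mathbb F_p$ with $\frac1p\mathbb Z/\mathbb Z\subset\mathbb T$. Put
$$J=\lfloor\tfrac1{50}\log_4p\rfloor,\qquad M=4^J,\qquad\text{so that }\ M^{50}\le p<(4M)^{50}.$$
Arrange $N=M\sum_{j=1}^J4^j\le2M^2$ coordinates into $M$ *towers*. Each tower has $J$ *levels*, and level $j$ has $4^j$ coordinates. Write $x_i$ for the part of $x$ in tower $i$, and $x_{ij}$ for its part in level $j$ of that tower. The Euclidean norm is $|\cdot|$.

Define a random *direction* $u\in\mathbb R^N$ as follows. Choose a uniform tower and an independent uniform $\lambda\in[1,2]$. In that tower, give each coordinate of level $j$ the value $\pm\lambda2^j$, with independent fair signs. All other coordinates are zero.

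**Proposition 7.** There are a subgroup $H\le\mathbb F_p^N$ and a real $H$-invariant trigonometric polynomial $\Phi$ on $\mathbb T^N$ with the following properties.

(a) Every $H$-invariant Lipschitz function $F:\mathbb T^N\to[0,1]$ satisfies $\operatorname{Var}F\le6J^{-1/2}\,\mathbb E\|\partial_uF\|_1$.

(b) $\hat\Phi$ is nonnegative and supported on $\|\xi\|_\infty\le CM$, and $\frac12\le\sum_{\xi\ne0}\hat\Phi(\xi)\le2$.

(c) $\|\partial_u\Phi\|_\infty\le C$ for every direction $u$, and $\mathbb E\|\partial_u\partial_{u'}\Phi\|_\infty\le C$ for independent directions $u,u'$.

*Proof.* **Step 1: the subgroup.** Let $\omega(r)=\min(r^{3/2},r^{1/2})$. For $\xi\in\mathbb Z^q$ put $W_q(\xi)=q\,\omega(|\xi|/\sqrt q)$. This is at least $1$ when $\xi\ne0$.

An integer vector with $|\xi|\le r\sqrt q$ has $\|\xi\|_1\le qs$, where $s=\min(r^2,r)$. Weighting each $\xi$ by $(s/(1+s))^{\|\xi\|_1}$ shows that the number of such vectors is at most
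$$(1+1/s)^{qs}(1+2s)^q\le e^{Cq\,\omega(r)}.$$
So there is an absolute constant $\beta$ with $\sum_{\xi\in\mathbb Z^q}e^{-\beta W_q(\xi)}\le2$ for all $q$.

For $\xi\in\mathbb Z^N$ let $W(\xi)=\sum_{i,j}W_{4^j}(\xi_{ij})$. The number of $\xi$ with $W(\xi)\le JM$ is at most $e^{\beta JM}2^{JM}\le e^{(\beta+1)JM}$. Each of them has $\|\xi\|_\infty\le\sqrt M(JM)^2<p$.

Choose a power $P=p^m$ between $e^{(\beta+2)JM}$ and $e^{(\beta+3)JM}$. Let $H$ be the image of a uniformly random linear map $h:\mathbb F_p^m\to\mathbb F_p^N$. A vector that is nonzero modulo $p$ annihilates $H$ with probability $1/P$. Hence, with probability $1-o(1)$,
$$W(\xi)>JM\quad\text{for every nonzero }\xi\in\mathbb Z^N\text{ that annihilates }H.\tag{3}$$

**Step 2: (3) implies (a).** Let $\mu=|\hat F|^2$ and $D_{ij}=\int|\nabla_{ij}F|$. Let $\gamma$ be a standard Gaussian vector in block $(i,j)$. Since $0\le F\le1$, for every $t>0$ we have
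$$\mu\{|\xi_{ij}|\ge1/t\}\le2\sum_\xi\mu(\xi)\big(1-e^{-2\pi^2t^2|\xi_{ij}|^2}\big)=\mathbb E\|F(\cdot+t\gamma)-F\|_2^2\le tD_{ij}.$$
As $\int_0^\infty\omega'(r)\,dr/r=4$, integration gives $\sum_\xi\mu(\xi)W_{4^j}(\xi_{ij})\le4\cdot2^jD_{ij}$. By (3),
$$JM\operatorname{Var}F\le4\sum_{i,j}2^jD_{ij}.$$
On the other hand, Khintchine's inequality and Cauchy–Schwarz give, for every $v\in\mathbb R^N$,
$$\mathbb E|u\cdot v|\ge\frac1{\sqrt2\,M}\sum_i\Big(\sum_j4^j|v_{ij}|^2\Big)^{1/2}\ge\frac1{M\sqrt{2J}}\sum_{i,j}2^j|v_{ij}|.$$
Taking $v=\nabla F(x)$ and integrating proves (a).

**Step 3: nested bumps.** Fix an even integer $R\ge e^{8(\beta+4)}$. On one tower define
$$\varphi_0=1,\qquad\varphi_j(x)=\varphi_{j-1}(x)^4\prod_{a\in\text{level }j}\cos^{2R}(\pi x_a).$$
Both $\varphi_j$ and $\sqrt{\varphi_j}$ have the form $\mathbb E\cos(2\pi\xi\cdot x)$, where $\xi$ has independent symmetric integer coordinates. Those in level $l\le j$ have variance at most $R4^{j-l}/2$, and the others vanish. For a direction $u$ in this tower, it follows in both cases that
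$$\mathbb E(\xi\cdot u)^2\le\sum_{l\le j}4^l\cdot\tfrac R2\,4^{j-l}\cdot4^{l+1}\le3R\,16^j.$$
In particular $|\partial_u\partial_{u'}\varphi_j|\le C16^j$.

Cauchy–Schwarz and the inequality $\sin^2\le2(1-\cos)$ give $|\partial_u\sqrt{\varphi_j}|\le C4^j(1-\sqrt{\varphi_j})^{1/2}$. Writing $q_j=-\log\varphi_j(x)$, we obtain
$$|\partial_u\varphi_j(x)|\le C4^j\sqrt{\varphi_j(1-\varphi_j)}\le C4^j\sqrt{q_j}\,e^{-q_j/2}.$$
The last expression is read as $0$ when $q_j=\infty$. By construction $q_{j+1}\ge4q_j$, so $\sum_j\sqrt{q_j}\,e^{-q_j/2}\le C$. Thus, at every point,
$$\sum_{j=1}^J4^{-j}|\partial_u\varphi_j|\le C,\qquad\sum_{j=1}^J4^{-j}|\partial_u\partial_{u'}\varphi_j|\le CM.\tag{4}$$
The first bound is the source of the gap, since it does not grow with $J$.

**Step 4: the function $\Phi$.** Put $n_0=0$ and $n_j=4^j$ for $j\ge1$. The mean of $\cos^{2R}(\pi x)$, over either $\mathbb T$ or $\mathbb F_p$, is $\binom{2R}R4^{-R}\le R^{-1/2}$. So the mean of $\varphi_j$ in either sense is at most $R^{-n_j/2}$.

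Let $j_1,\dots,j_M$ be independent. Each equals $j\in\{1,\dots,J\}$ with probability $4^{-j}$, and equals $0$ otherwise. The sum $\sum_in_{j_i}$ has mean $JM$ and variance at most $2M^2$. So the event $\mathcal E=\{\sum_in_{j_i}\ge JM/2\}$ has probability at least $\frac34$.

For a set $I$ of at most two towers, $\mathcal E$ implies the event $\mathcal E_I=\{\sum_{i\notin I}n_{j_i}\ge JM/4\}$. Define
$$\Phi(x)=\sum_{t\in\mathbb F_p^m}\mathbb E\Big[1_{\mathcal E}\prod_i\varphi_{j_i}\big(x_i+h(t)_i\big)\Big],\qquad Z_I(x)=\sum_{t\in\mathbb F_p^m}\mathbb E\Big[1_{\mathcal E_I}\prod_{i\notin I}\varphi_{j_i}\big(x_i+h(t)_i\big)\Big],$$
with expectations over the $j_i$. These functions are $H$-invariant and have nonnegative Fourier coefficients. In particular each attains its maximum at $0$.

For $t\ne0$, the point $h(t)$ is uniform in $\mathbb F_p^N$. So the terms with $t\ne0$ in $Z_I(0)$ have total expectation at most $PR^{-JM/8}\le e^{-JM}$ over the choice of $h$. We may therefore fix $h$ such that (3) holds and $Z_I\le2$ everywhere, for every $I$.

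Then $\frac34\le\Phi(0)\le Z_\emptyset(0)\le2$ and $\hat\Phi(0)\le PR^{-JM/4}\le\frac14$. Every frequency of $\Phi$ has $\|\xi\|_\infty\le RM$. This proves (b).

Let $u$ lie in tower $i$. Differentiate $\Phi$, take absolute values inside, and replace $1_{\mathcal E}$ by $1_{\mathcal E_{\{i\}}}$. Averaging over $j_i$ with (4) gives $|\partial_u\Phi|\le CZ_{\{i\}}\le C$.

The same argument gives $|\partial_u\partial_{u'}\Phi|\le C$ when $u,u'$ lie in different towers, and $|\partial_u\partial_{u'}\Phi|\le CM$ when they lie in the same tower. The latter case has probability $1/M$. This proves (c). $\square$

## 5. From the torus to a finite metric

The function $\Phi(0)-\Phi$ need not satisfy the triangle inequality. We first make it do so approximately. We then pass to a larger finite group and remove the error. Set
$$\delta=\tfrac1{100},\quad\epsilon=\tfrac1J,\quad\eta=M^{-20},\quad\ell=\epsilon/\eta,\quad T=M^{80},\quad k=M^{130}.$$
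For a function $F$ and two given points $x,x'$, write $\Delta F=F(x)+F(x')-F(x+x')$.

### 5.1 An approximate metric

For a small absolute constant $c_0$, define
$$A(x)=\frac{c_0}{\log J}\sum_{\substack{1\le r\le J\\ r\text{ odd}}}\frac{\Phi(0)-\Phi(rx)}{r^2}=\sum_{\xi\ne0}\alpha_\xi\big(1-\cos(2\pi\xi\cdot x)\big).$$
This function is $H$-invariant. Its coefficients satisfy $\alpha_\xi\ge0$ and $c/\log J\le\sum\alpha_\xi\le1$, and its frequencies satisfy $\|\xi\|_\infty\le M^2$. Hence $0\le A\le2$, and $A$ is $M^5$-Lipschitz for $\|\cdot\|_\infty$. If $c_0$ is small enough, then
$$\|\partial_uA\|_\infty\le\delta,\qquad\mathbb E\|\partial_u\partial_{u'}A\|_\infty\le\delta/\epsilon,\qquad\Delta A\ge-\delta\epsilon.\tag{5}$$
The first two bounds follow from Proposition 7(c). For the third, the function
$$\sum_{r\ge1\text{ odd}}\frac{1-\cos2\pi rt}{r^2}=\frac{\pi^2}2\|t\|$$
is subadditive, and the terms with $r>J$ contribute at most $2/J$.

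For $v\in\mathbb R^k$ and independent directions $u_1,\dots,u_k$, put
$$\bar A(v)=\mathbb EA\Big(\sum_iv_iu_i\Big),\qquad\Psi(v)=\sum_i\mathbb EA(v_iu),\qquad B(v)=\|v\|_1-\Psi(v).$$
By (5), $\Psi$ is $\delta$-Lipschitz for $\|\cdot\|_1$. So $(1-\delta)\|v\|_1\le B(v)\le\|v\|_1$.

**Lemma 8.** (i) The function $e^{-B/\epsilon}$ is positive definite on $\mathbb R^k$.

(ii) At points $v,v'$ with $\|v'\|_1\le\|v\|_1$, we have $|\Delta\bar A-\Delta\Psi|\le3\delta\|v\|_1\|v'\|_1/\epsilon$.

*Proof.* (i) Write $u=\lambda u_0$. There is a finite measure $\nu$ on $(0,\infty)$ with
$$\int(1-\cos st)\,d\nu(s)=\mathbb EA(tu_0)\le\delta|t|.$$
Averaging over $t\in[0,2/s_0]$ gives $\nu[s_0,\infty)\le2\delta/s_0$. Averaging over $\lambda$ then gives $\mathbb EA(tu)=\int_0^\infty(1-\cos st)\,m(s)\,ds$, where
$$m(s)=\int_{[s/2,s]}\frac{d\nu(s')}{s'}\le\frac{8\delta}{s^2}.$$
Also $|t|=\frac2\pi\int_0^\infty(1-\cos st)s^{-2}\,ds$, and $8\delta<2/\pi$. So $|t|-\mathbb EA(tu)$ is a nonnegative mixture of the functions $1-\cos st$. The Lévy–Khintchine formula now gives (i).

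(ii) Let $E=\bar A-\Psi$. Then $E(0)=0$ and $\partial_iE(v)=\partial_i\bar A(v)-\partial_i\bar A(v_ie_i)$. For $i'\ne i$, (5) gives $|\partial_i\partial_{i'}\bar A|\le\delta/\epsilon$. Hence $|\partial_iE(v)|\le\delta\|v\|_1/\epsilon$ everywhere. It follows that
$$|E(v+v')-E(v)|\le2\delta\|v\|_1\|v'\|_1/\epsilon,\qquad|E(v')|\le\delta\|v'\|_1^2/\epsilon.\qquad\square$$

### 5.2 The graph

Let $\Gamma_1=(\mathbb F_p^N/H)^T$, so $\log|\Gamma_1|\le M^{83}$. Let $\Gamma_2$ be an $\mathbb F_p$-vector space with $(20\ell)^k\le|\Gamma_2|<p(20\ell)^k$. Put $\Gamma=\Gamma_1\times\Gamma_2$. For $x\in\Gamma$ with first component $(x^{(1)},\dots,x^{(T)})$, define
$$\mathbf A(x)=\frac1T\sum_{t=1}^TA(x^{(t)}).$$

Let $\mathbf u\in\mathbb R^{NT}$ consist of $T$ independent directions. Round $\eta\mathbf u$ to
$$\bar{\mathbf u}=\lfloor p\eta\mathbf u+\zeta\rfloor/p,$$
where $\zeta$ is uniform in $[0,1)^{NT}$ and the floor is taken in each coordinate. We regard $\bar{\mathbf u}$ as an element of $\Gamma_1$.

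Take independent generators $s_i=(\bar{\mathbf u}_i,z_i)$ for $1\le i\le k$, with $z_i$ uniform in $\Gamma_2$ and independent of $\bar{\mathbf u}_i$. Let $G$ be the Cayley graph with $S=\{\pm s_i\}$. Define $\pi:\mathbb Z^k\to\Gamma$ by $\pi(y)=\sum_iy_is_i$.

**Lemma 9.** With probability $1-o(1)$, all of the following hold.

(i) $|\mathbf A(\pi y)-\bar A(\eta y)|\le\eta$ whenever $\|y\|_1\le2\ell$.

(ii) $\sum_{0\ne y\in\ker\pi}e^{-\|y\|_1/(4\ell)}\le\eta$.

(iii) Every character $\theta$ that is nonzero on $\Gamma_2$ satisfies $\frac1k\sum_i\|\theta(s_i)\|^{1/2}\ge(1000\ell)^{-1/2}$.

(iv) Every $f:\Gamma_1\to[0,1]$, regarded also as a function on $\Gamma$, satisfies $\mathbb E\|f(\cdot+\bar{\mathbf u})-f\|_1\le b(f)+\eta$.

*Proof.* (i) Rounding changes $\mathbf A(\pi y)$ by at most $2\ell M^5/p\le\eta/2$. Without rounding, it is an average of $T$ independent variables in $[0,2]$ with mean $\bar A(\eta y)$. By Hoeffding's inequality, a deviation of $\eta/2$ has probability at most $2e^{-M^{40}/8}$. There are at most $(2k+1)^{2\ell}\le e^{M^{21}}$ choices of $y$.

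(ii) A vector outside $p\mathbb Z^k$ lies in $\ker\pi$ with probability $1/|\Gamma_2|$. Also $\sum_{y\in\mathbb Z}e^{-|y|/(4\ell)}\le9\ell$. So the expected sum is at most
$$(9/20)^k+\big(1+3e^{-p/(4\ell)}\big)^k-1=o(\eta).$$

(iii) Put $\tau=1/(1000\ell)$. For a fixed such $\theta$, the values $\theta(s_i)$ are independent and uniform in $\mathbb F_p$. Therefore
$$\mathbb E\exp\big(-\sqrt{\|\theta(s_i)\|/\tau}\big)\le4\tau+1/p\le5\tau.$$
By Markov's inequality, (iii) fails for $\theta$ with probability at most $(5e\tau)^k$. Finally, $|\Gamma|(5e\tau)^k\le p|\Gamma_1|(e/10)^k=o(1)$.

(iv) We have $k\eta^2=M^{90}$. By Hoeffding's inequality and a union bound, for every character $\theta$ of $\Gamma_1$ the average $\frac1k\sum_i\cos2\pi\theta(\bar{\mathbf u}_i)$ is within $\eta$ of its mean. Parseval's identity gives (iv) for indicators. Integrating over level sets gives it for all $f$. $\square$

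Fix generators with these properties. We have $d=2k$ and $k\le\log n\le M^{131}$. Thus $\log d\asymp\log\log n\asymp J\asymp\log p$.

### 5.3 There are no sparse cuts

We first show that every smooth $H^T$-invariant function $F:\mathbb T^{NT}\to[0,1]$ satisfies
$$\operatorname{Var}F\le CJ^{-1/2}\,\mathbb E\|\partial_{\mathbf u}F\|_1.\tag{6}$$

For a metric probability space $(X,\mu)$, let $\mathrm{Is}(X)=\inf_V\mu^+(V)/\min(\mu(V),1-\mu(V))$, where $\mu^+$ is outer Minkowski content. Bobkov and Houdré [BH, Theorem 1.1] proved that
$$\mathrm{Is}(X^T)\ge\mathrm{Is}(X)/(2\sqrt6)$$
for the product measure and the $\ell_2$ product metric. Their regularity hypothesis is that $|\nabla F|^2=\sum_t|\nabla_tF|^2$ almost everywhere for Lipschitz $F$, where $|\nabla F|$ denotes the metric modulus of the gradient. On a torus whose metric comes from a norm, this holds by Rademacher's theorem.

Give $X=\mathbb T^N/H$ the metric of the norm whose unit ball is the zonotope with support function $v\mapsto\mathbb E|u\cdot v|$. The modulus of the gradient is then $\mathbb E|\partial_uF|$ almost everywhere. Applying Proposition 7(a) to $(1-\operatorname{dist}(\cdot,V)/t)_+$ and letting $t\to0$ gives $\mathrm{Is}(X)\ge\sqrt J/12$. By [BH] and the co-area inequality,
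$$\operatorname{Var}F\le\|F-\operatorname{median}F\|_1\le\frac C{\sqrt J}\int\Big(\sum_{t=1}^T\big(\mathbb E|u\cdot\nabla_tF|\big)^2\Big)^{1/2}.$$
The components of $\mathbf u$ are independent and symmetric. By the inequalities of Khintchine and Jensen, the integrand is at most $\sqrt2\,\mathbb E|\partial_{\mathbf u}F|$. This proves (6).

**Lemma 10.** $\psi(G)\ge c\eta\sqrt J$. In particular, $\pi$ is onto.

*Proof.* Take $f=1_V$ from Lemma 6 and write $b=b(f)$. Then $\operatorname{Var}f\ge\frac3{16}$, and it suffices to show that $b\ge c\eta\sqrt J$.

*Removing $\Gamma_2$.* Lemma 5 gives
$$\sum_\theta|\hat f(\theta)|^2\|\theta(s)\|^{1/2}\le\int_0^\infty\min\big(1,t^{-2}\|f(\cdot+s)-f\|_1\big)\,dt=2\|f(\cdot+s)-f\|_1^{1/2}.$$
Let $f_1$ be the average of $f$ over $\Gamma_2$, so $b(f_1)\le b$. Averaging the last display over the $s_i$ and using Lemma 9(iii), we get
$$\operatorname{Var}f-\operatorname{Var}f_1\le C\sqrt{\ell b}.\tag{7}$$

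*Passing to the torus.* Let $F_1(x)=f_1(\lfloor px\rfloor/p)$ on $\mathbb T^{NT}$. This function is $H^T$-invariant and has the same variance as $f_1$. By the definition of the rounding and Lemma 9(iv),
$$b_1:=\mathbb E\|F_1(\cdot+\eta\mathbf u)-F_1\|_1=\mathbb E\|f_1(\cdot+\bar{\mathbf u})-f_1\|_1\le b+\eta.$$

*Pushing along a random word.* Let $Y$ be the sum of $M$ independent copies of $M^{-2}\mathbf u$. It is a word of $1/(M\eta)$ steps, each distributed as $\eta\mathbf u$. Telescoping gives
$$\mathbb E\|F_1(\cdot+Y)-F_1\|_2^2\le\mathbb E\|F_1(\cdot+Y)-F_1\|_1\le\frac{b_1}{M\eta}.\tag{8}$$
For $\xi\in\mathbb Z^N$ we have
$$\big|\mathbb Ee^{2\pi iM^{-2}\xi\cdot u}\big|\le1-\frac cM\min\big(1,M^{-4}\|\xi\|_\infty^2\big).$$
Indeed, with probability $1/M$ the direction $u$ lies in the tower of a fixed largest coordinate of $\xi$. In that case, average over the sign of this coordinate and use $\mathbb E_\lambda|\cos\lambda s|\le1-c\min(1,s^2)$.

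If $\xi\in\mathbb Z^{NT}$ has $\|\xi\|_1\ge M^7$, then $\sum_t\|\xi^{(t)}\|_\infty^2\ge M^7/N\ge M^4$. Hence $|\mathbb Ee^{2\pi i\xi\cdot Y}|\le e^{-c}$. By (8) and Parseval's identity,
$$\sum_{\|\xi\|_1\ge M^7}|\hat F_1(\xi)|^2\le\frac{Cb_1}{M\eta}.$$

*Smoothing.* Define $F$ by $\hat F(\xi)=e^{-\|\xi\|_1/M^8}\hat F_1(\xi)$. This is convolution with a product of Poisson kernels, so $F$ is smooth, $H^T$-invariant and $[0,1]$-valued. The last display gives
$$\operatorname{Var}F_1\le\operatorname{Var}F+\frac2M+\frac{Cb_1}{M\eta}.\tag{9}$$
Since $\|\mathbf u\|_\infty\le M$, Parseval's identity gives $\|\partial_{\mathbf u}^2F\|_1\le\|\partial_{\mathbf u}^2F\|_2\le CM^{18}$. Convolution does not increase $L_1$ differences, so Taylor's formula gives
$$\mathbb E\|\partial_{\mathbf u}F\|_1\le b_1/\eta+C\eta M^{18}\le b/\eta+2.$$
Combining this with (6), (7) and (9),
$$\frac3{16}\le C\sqrt{\frac b{\eta J}}+\frac C{\sqrt J}\Big(\frac b\eta+2\Big).$$
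For large $J$ this forces $b\ge c\eta\sqrt J$. $\square$

### 5.4 The metric

Define on $\Gamma$
$$K(x)=\sum_{y\in\pi^{-1}(x)}e^{-B(\eta y)/\epsilon},\qquad\sigma(x)=\epsilon\big(K(0)-K(x)\big),\qquad\rho(x)=\mathbf A(x)+\sigma(x)+6\eta\,1_{x\ne0}.$$
On short words, the term $-\Psi$ in $B$ cancels $\mathbf A$ to first order. The concavity of $1-e^{-t}$ will absorb the remaining error.

**Lemma 11.** The function $\rho$ defines an invariant metric of negative type. It satisfies $\rho(s_i)\le9\eta$ and $\mathbb E_x\rho(x)\ge c/\log J$.

*Proof.* By Lemma 8(i), $K$ is positive definite. So all three summands of $\rho$ have the form (1). The frequencies of $A$ are nonzero modulo $p$, so $\mathbb E\rho\ge\mathbb E\mathbf A=\sum\alpha_\xi\ge c/\log J$. By (5) and the bound on the rounding error,
$$|\mathbf A(x+s_i)-\mathbf A(x)|\le\delta\eta+M^5/p\le2\delta\eta.\tag{10}$$

Let $g(t)=\epsilon(1-e^{-t/\epsilon})$. Suppose $y$ is an $\ell_1$-shortest preimage of $x$. Every other preimage is $y+y_0$ with $0\ne y_0\in\ker\pi$, and $\|y+y_0\|_1\ge\|y_0\|_1/2$. By Lemma 9(ii), these other preimages contribute at most $\eta$ to $K(x)$. In particular $1\le K(0)\le1+\eta$. Therefore
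$$
\begin{aligned}
\sigma(x)&\le g(B(\eta y))+\eta&&\text{for every preimage }y\text{ of }x,\\
\sigma(x)&\ge g(B(\eta y))-\eta&&\text{for a shortest preimage }y\text{ of }x.
\end{aligned}\tag{11}
$$
Together with (10), this gives $\rho(s_i)\le9\eta$.

It remains to prove $\Delta\rho\ge0$ at nonzero points $x,x'$. Let $y,y'$ be shortest preimages. Put $v=\eta y$, $v'=\eta y'$, $a=\|v\|_1$ and $a'=\|v'\|_1$, and assume $a\ge a'$. Below, $\Delta\mathbf A$ is taken at $x,x'$, and $\Delta\Psi$ and $\Delta(g\circ B)$ are taken at $v,v'$. By (11),
$$\Delta\rho\ge\Delta\mathbf A+\Delta(g\circ B)+3\eta.$$

We have $|\Delta\Psi|\le2\delta a'$ and $B(v+v')\le B(v)+B(v')+\Delta\Psi$. Put $\kappa=e^{-(B(v)+B(v'))/\epsilon}$. Since $g$ is increasing and concave,
$$g(B(v+v'))\le g(B(v)+B(v'))+\kappa\,\Delta\Psi.$$
Moreover $g(t)+g(t')-g(t+t')=g(t)g(t')/\epsilon$. Also $g(B(v))\ge\frac12\min(a,\epsilon)$, and likewise for $v'$. Hence
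$$\Delta\rho\ge\Delta\mathbf A-\kappa\,\Delta\Psi+\frac{\min(a,\epsilon)\min(a',\epsilon)}{4\epsilon}+3\eta.\tag{12}$$

*Case $a\ge\epsilon$.* By (10) and $\mathbf A\ge0$ we have $\Delta\mathbf A\ge-2\delta a'$. By (5) we have $\Delta\mathbf A\ge-\delta\epsilon$. Also
$$\kappa|\Delta\Psi|\le2\delta a'e^{-a'/(2\epsilon)}\le2\delta\min(a',\epsilon).$$
So (12) gives $\Delta\rho\ge(\frac14-4\delta)\min(a',\epsilon)\ge0$.

*Case $a<\epsilon$.* Lemma 9(i) applies to $y$, $y'$ and $y+y'$. With Lemma 8(ii) it gives
$$\Delta\mathbf A\ge\Delta\Psi-3\delta aa'/\epsilon-3\eta.$$
Since $1-\kappa\le2a/\epsilon$, we have $(1-\kappa)|\Delta\Psi|\le4\delta aa'/\epsilon$. So (12) gives $\Delta\rho\ge(\frac14-7\delta)aa'/\epsilon\ge0$. $\square$

### 5.5 Conclusion

**Proof of Theorem 1.** Lemmas 10 and 11 give $\psi(G)\ge c\eta\sqrt J$ and $\mathbb E_s\rho(s)/\mathbb E_x\rho(x)\le C\eta\log J$. Since $J\asymp\log p$, this is the stated inequality.

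Every $L_1$ semimetric on $\Gamma$ is a nonnegative combination of cut semimetrics. An embedding of distortion $D$ would therefore give $\psi(G)\le D\,\mathbb E_s\rho(s)/\mathbb E_x\rho(x)$. This proves the bound on the distortion. $\square$

**Proof of Corollary 2.** Write the group of Theorem 1 as $\mathbb F_p^{r}\subset\mathbb T^{r}$, with $r=r(p)$ and metric $\rho_p$. For $\zeta$ uniform in $[0,1)^r$, put
$$\tilde\rho_p(x,x')=\mathbb E_\zeta\,\rho_p\Big(\frac{\lfloor px+\zeta\rfloor-\lfloor px'+\zeta\rfloor}p\Big).$$
This is an average of pullbacks of $\rho_p$. It is a continuous metric of negative type on $\mathbb T^r$ that extends $\rho_p$. It is invariant because the integrand is $\mathbb Z^r$-periodic in $\zeta$.

Sum these metrics over all large primes $p$, with rapidly decreasing positive weights. The result is a continuous invariant metric of negative type on $\prod_p\mathbb T^{r(p)}$. It contains a rescaled copy of every $\rho_p$, so it has no bi-Lipschitz embedding into $L_1$.

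By Kronecker's theorem, this group has a dense subgroup isomorphic to $\mathbb Z$. A bi-Lipschitz embedding of that subgroup into $L_1$ would extend to the whole group by completeness of $L_1$. So none exists. $\square$
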